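\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,slashed,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\renewcommand{\L}{\mathcal L}
\renewcommand{\H}{\mathcal H}
\newcommand{\Q}{\mathcal Q}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\sn}{\slashed\nabla}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Soliton resolution with an inverse-square potential]{Soliton resolution for the energy-critical wave equation with an inverse-square potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
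We prove soliton resolution for the focusing energy-critical wave equation with an inverse-square potential in dimensions three and four, with no symmetry or size restriction. Let a solution be bounded in the energy space. Then every sequence of times tending to the end of its lifespan has a subsequence along which it splits into a fixed radiation term, finitely many solitons, and an error that vanishes in the energy space. The result covers global solutions and finite-time blowup, and both attractive and repulsive potentials.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns large solutions to the focusing energy-critical wave equation with an inverse-square potential. Let $d\in\{3,4\}$ and $p=\frac{d+2}{d-2}$, and let $\L_a$ be the Friedrichs extension of $-\Delta+a|x|^{-2}$. The equation is
\begin{equation}\label{nlw}
\partial_t^2u+\L_au=|u|^{p-1}u,\qquad \vec u(0)\in\H:=\dot H^1\times L^2,
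\end{equation}
where $u$ is real-valued and $\vec u=(u,\partial_tu)$. We assume throughout that
\begin{equation}\label{range}
\nu:=\sqrt{(\tfrac{d-2}2)^2+a}>\tfrac1p .
\end{equation}
This is the range $a>-(\frac{d-2}2)^2+c_d$, with $c_3=\frac1{25}$ and $c_4=\frac19$, in which Miao, Murphy and Zheng \cite{MMZ} developed the local theory. The energy
\[
E[\vec u]=\int\tfrac12|\nabla_{t,x}u|^2+\tfrac a2|x|^{-2}u^2-\tfrac1{p+1}|u|^{p+1}\,dx
\]
is conserved. Both it and the equation are invariant under $u\mapsto\lambda^{\frac{d-2}2}u(\lambda t,\lambda x)$. Spatial translations and Lorentz boosts are not symmetries when $a\neq0$.

It is shown in \cite{MMZ} that solutions below the ground state threshold either scatter or blow up. Above the threshold one expects bounded solutions to resolve into solitons and radiation. There are two kinds of solitons: stationary solutions attached to the singularity of the potential, and traveling waves of the equation without potential, located far from the origin relative to their size.

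Let $\Q_a$ be the set of nonzero $Q\in\dot H^1$ with $\L_aQ=|Q|^{p-1}Q$. It contains the ground state
\[
W_a(x)=c_a|x|^{-\frac{d-2}2-\nu}\bigl(1+|x|^{-(p-1)\nu}\bigr)^{-\frac{d-2}2}
\]
for a suitable $c_a>0$. For $|\ell|<1$ we write $Q^\ell(t,x)=Q\bigl((I-\ell\otimes\ell)^{-\frac12}(x-t\ell)\bigr)$.

\begin{definition}\label{D:multi}
A \emph{multi-soliton sequence} is a sequence $\sum_{j=1}^J\vec Q_{j,n}(0)$, with $J\geq0$, where
\[
Q_{j,n}(t,x)=\lambda_{j,n}^{-\frac{d-2}2}Q_j^{\ell_j}\bigl(\tfrac t{\lambda_{j,n}},\tfrac{x-x_{j,n}}{\lambda_{j,n}}\bigr),\qquad
\bigl|\log\tfrac{\lambda_{j,n}}{\lambda_{k,n}}\bigr|+\tfrac{|x_{j,n}-x_{k,n}|}{\lambda_{j,n}}\to\infty\quad(j\neq k),
\]
and each soliton is either
\begin{itemize}
\item \emph{pinned}: $Q_j\in\Q_a$, $\ell_j=0$ and $x_{j,n}\equiv0$; or
\item \emph{free}: $Q_j\in\Q_0$, $|\ell_j|<1$ and $|x_{j,n}|/\lambda_{j,n}\to\infty$.
\end{itemize}
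\end{definition}

Our main result is the following.

\begin{theorem}\label{T:main}
Assume \eqref{range}. Let $u$ be a solution to \eqref{nlw} with maximal forward lifespan $[0,T_+)$ and $\sup_{0\le t<T_+}\|\vec u(t)\|_\H<\infty$.
\begin{itemize}
\item[(i)] If $T_+=\infty$, there is a finite-energy solution $v$ to $(\partial_t^2+\L_a)v=0$ with the following property. Every sequence $t_n\to\infty$ has a subsequence along which
\[
\vec u(t_n)=\vec v(t_n)+\sum_{j=1}^J\vec Q_{j,n}(0)+o_\H(1)
\]
for a multi-soliton sequence with $\lambda_{j,n}/t_n\to0$ and $x_{j,n}/t_n\to\ell_j$.
\item[(ii)] If $T_+<\infty$, there are $\vec u_*\in\H$ and a finite set $\mathcal Z\subset\R^d$ with the following property. Every sequence $t_n\uparrow T_+$ has a subsequence along which
\[
\vec u(t_n)=\vec u_*+\sum_{j=1}^J\vec Q_{j,n}(0)+o_\H(1)
\]
for a multi-soliton sequence with $\frac{\lambda_{j,n}}{T_+-t_n}\to0$ and $\frac{z_j-x_{j,n}}{T_+-t_n}\to\ell_j$ for some $z_j\in\mathcal Z$.
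\end{itemize}
\end{theorem}

Thus the solution minus its radiation approaches the family of decoupled multi-solitons continuously in time. No nondegeneracy of the stationary solutions is assumed. For radial solutions the statement takes the familiar form.

\begin{corollary}\label{C:radial}
If $u$ is moreover radial, then there are $J\ge0$, signs $\iota_j$, and scales $\lambda_1(t)\ll\dots\ll\lambda_J(t)$ such that, as $t\to T_+$,
\[
\vec u(t)-\sum_{j=1}^J\iota_j\bigl(\lambda_j(t)^{-\frac{d-2}2}W_a(\cdot/\lambda_j(t)),0\bigr)
\]
equals $\vec v(t)+o_\H(1)$ in case (i) and $\vec u_*+o_\H(1)$ in case (ii).
\end{corollary}

For $a\neq0$, the only earlier resolution theorem that we know of is due to Li, Miao and Zhao \cite{LMZ}. It treats radial solutions in dimensions $d\geq3$ when $2\nu\in\{3,5,7,\dots\}$, and they pose the removal of this restriction as an open problem. Corollary~\ref{C:radial} removes it for $d\in\{3,4\}$ in the range \eqref{range}, and Theorem~\ref{T:main} removes the radial assumption as well. Threshold solutions were studied in \cite{YZ}.

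For $a=0$, radial soliton resolution is known in all dimensions \cite{DKM3,DKModd,DKMM,JL}. Without symmetry, Duyckaerts, Jia, Kenig and Merle \cite{DJKM} obtained the decomposition along one sequence of times for $d\in\{3,4,5\}$. Recently Chen, Holmer and Shen \cite[Theorem~2.4]{CHS2} obtained it along a subsequence of any prescribed sequence, for global solutions with $d=3$ and $a=0$. Their work is the closest to ours and contains Theorem~\ref{T:main}(i) in that case. They also show that the set of velocities does not depend on the subsequence, a question that we do not address. By their counterexample \cite{CHS1}, the profiles do in general depend on the subsequence, already when $a=0$. Our argument includes $a=0$ because free solitons have to be treated, but our purpose is the case $a\ne0$.

The potential causes two difficulties that go beyond the loss of symmetry. First, for general $a$ the linear flow has no Huygens principle, and the exterior energy estimates for the individual spherical harmonics need not be uniform. Non-radiative linear waves may decay arbitrarily slowly in space. Second, when $\nu$ is small the pinned solitons have long tails, which dominate the virial quantities that one would like to use.

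The proof rests on a monotone quantity $\Theta$ associated with a light cone. It comes from the multiplier $(t^2-|x|^2)^{-1/2}(t\partial_t+x\cdot\nabla+\frac{d-2}2)$, which originates in the theory of wave maps \cite{Gr,ST} and was used for semilinear waves in \cite{DJKM,MMZ}. In the latter works the singular weight is regularized, and the resulting bound grows like a power of a logarithm. We instead remove the incoming wave from the solution by solving an auxiliary nonlinear equation, which gives an estimate with no loss (Proposition~\ref{P:mor}). It implies that on large scales the solution consists of outgoing radiation and finitely many clusters moving along rays.

The main task is then to exclude elastic collisions within a cluster, which is also the central issue in \cite{DKModd,JL,CHS2}. As in those works we use both time directions, but we use no modulation analysis. Suppose that a cluster emits no radiation and is at rest in the remote past and future. We apply the monotonicity formula in a forward cone and a backward cone with vertices at times $\mp L$. In each cone $\Theta$ decreases to the energy of the cluster. When the two inequalities are added the virial terms cancel, and we obtain, roughly,
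\[
\frac1L\int_{-L}^L\|\partial_tu\|_2^2\,dt\lesssim\int\min\bigl(1,\tfrac{|x|^2}{L^2}\bigr)|\nabla_{t,x}u(0)|^2\,dx .
\]
We show that the right-hand side is $o(1/L)$, after subtracting a ground state with the same tail if $\nu\le\frac12$. Hence the cluster is stationary. An induction on its energy then gives the decomposition.

The paper is organized as follows.
\begin{itemize}
\item Section~\ref{S:notation} contains the local theory, the linear estimates, and a concentration lemma.
\item Section~\ref{S:mor} proves the Morawetz estimate.
\item Section~\ref{S:rigid} precludes elastic collisions.
\item Section~\ref{S:cluster} decomposes a cluster into solitons.
\item Section~\ref{S:proof} proves Theorem~\ref{T:main} and Corollary~\ref{C:radial}.
\end{itemize}

\section{Notation and lemmas}\label{S:notation}

We write $r=|x|$, $V=ar^{-2}$, $\Box_a=\partial_t^2+\L_a$, $f(u)=|u|^{p-1}u$, $F(u)=\frac1{p+1}|u|^{p+1}$ and $q=\frac{2(d+1)}{d-2}$. The \emph{axis} is the line $\{x=0\}$ in space-time, $\sn$ is the angular gradient, and $\bar u$ is the spherical mean of $u$. We use the densities
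\[
e(u)=\tfrac12(|\nabla_{t,x}u|^2+Vu^2)-F(u),\quad \mathsf L(u)=u_t^2-e(u),\quad m(u)=|\nabla_{t,x}u|^2+\tfrac{u^2}{r^2}+|u|^{p+1}
\]
and the operators
\[
\Lambda=x\cdot\nabla+\tfrac{d-2}2,\qquad D=t\partial_t+\Lambda,\qquad A_\pm=\partial_r+\tfrac1r\bigl(\tfrac{d-2}2\pm\nu\bigr).
\]
By Hardy's inequality, $\langle\L_av,v\rangle=\|A_\pm v\|_2^2+\|\sn v\|_2^2\sim\|\nabla v\|_2^2$. On spherical harmonics of degree $k$, $\L_a$ acts as the Bessel operator of order $\nu_k=\sqrt{\nu^2+k(k+d-2)}$. Note that $\nu_k>1$ for $k\geq1$. Local norms are defined by $\|\vec u\|_{\H(B)}=\|\nabla_{t,x}u\|_{L^2(B)}+\|u\|_{L^{p+1}(B)}$.

We allow a forcing term and consider
\begin{equation}\label{forced}
\Box_au=f(u)+g,\qquad g\in L^2_{t,x}\ \text{locally in time}.
\end{equation}
Away from the axis, this lets us regard the potential as part of $g$ and take $a=0$. A solution that is bounded in $\H$ obeys
\begin{equation}\label{morrey}
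\iint_{\mathcal B}m(u)\,dx\,dt\le Ms\quad\text{for every space-time ball $\mathcal B$ of radius $s$}.
\end{equation}
Here the term $u^2/r^2$ is controlled by the other two, by the Hardy and H\"older inequalities. Hence \eqref{morrey} survives scaling, translations and Lorentz transformations, up to the value of $M$.

\subsection{Local theory}
Let $S=L_t^pL_x^{2p}\cap L^q_{t,x}$. Under \eqref{range}, the Strichartz estimates of \cite{BPSTZ} (see \cite[Section~2]{MMZ}) give
\[
\|\vec v\|_{L_t^\infty\H}+\|v\|_S\lesssim\|\vec v(t_0)\|_\H+\|\Box_av\|_{L_t^1L_x^2}.
\]
They also hold for the pair with the same scaling whose time exponent is slightly less than $p$. By interpolation, linear solutions satisfy
\begin{equation}\label{interp}
\|v\|_S\lesssim\|v\|_{L_t^\infty L_x^{p+1}}^c\|\vec v\|_\H^{1-c}\quad\text{for some }c>0.
\end{equation}

Solutions are understood to lie locally in $C_t\H\cap S$. When $a=0$ this class is Lorentz invariant. Indeed, a localized solution is a superposition of free waves truncated in time, and the energy of a free wave controls its energy and $S$ norm in any fixed frame; compare \cite[Section~2]{KM}. Extension of data, finite speed of propagation, and the contraction argument based on $\|f(u)\|_{L^1_tL^2_x}\le\|u\|_S^p$ give the following standard lemma.

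\begin{lemma}[Small data]\label{L:small}
There is $\eps_1>0$ with the following property. Let $B$ be a ball or the complement of a ball, and let $\mathcal U$ be the domain of dependence of $\{t_0\}\times B$. Suppose that $u$ solves \eqref{forced} and
\[
\|\vec u(t_0)\|_{\H(B)}+\|g\|_{L^1_tL^2_x(\mathcal U)}\le\eps\le\eps_1.
\]
Then $u$ agrees on $\mathcal U$ with a global solution of size $O(\eps)$ in $L^\infty_t\H\cap S$. That solution is Lipschitz in the data and in $g$, and it differs from the linear evolution of its data by $O(\eps^p+\|g\|_{L^1_tL^2_x})$. If $a=0$, these bounds hold in any fixed Lorentz frame.

If we add to the data those of a linear solution $v$ with $\|v\|_{S([t_0,\infty))}\le\eta\le\eps_1$, then for $t\geq t_0$ the solution changes by $v+O(\eta)$ in $L^\infty_t\H\cap S$.
\end{lemma}

In particular, suppose that a sequence of solutions with $g_n\to0$ converges in $H^1_\loc$ of space-time to $0$ or to a stationary solution. Then it converges locally in the energy norm on each time slice, uniformly in time. If $a=0$, it does so on each spacelike hyperplane.

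We will use the local conservation laws
\begin{gather}
\partial_te-\nabla\cdot(u_t\nabla u)=gu_t,\label{energy}\\
\partial_t(u_t\nabla u)-\nabla\cdot(\nabla u\otimes\nabla u)-\nabla\mathsf L=g\nabla u+\tfrac12u^2\nabla V\qquad(x\neq0),\label{momentum}
\end{gather}
and the identities obtained from the multipliers $\phi u$ and $\phi\,x\cdot\nabla u$ with $\phi$ smooth. To justify them, regard $u$ as a linear solution with a source in $L^1_tL^2_x$. Approximate the data and the source by finite sums of spherical harmonics with Hankel transforms in $C_c^\infty(0,\infty)$. For these approximations, the boundary terms at $r=\eps$ are $O(\eps^{2\nu})$.

\subsection{Linear estimates}

\begin{lemma}\label{L:conf}
Let $v$ solve $\Box_av=0$ with compactly supported data in $\H$ at time $t_0\geq0$. Define $\mathcal N$ in either of the following ways.
\begin{itemize}
\item[(a)] If the data are supported in $r\le R$ and $t_0\le R$, let $\mathcal N=R\|\vec v(t_0)\|_\H$.
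\item[(b)] If the data are supported in $\frac12t_0\le r\le3t_0$, let $\mathcal N=t_0\,\omega$, where
\[
\omega=\|v_t+v_r\|_2+\|\sn v\|_2+\|(1-\tfrac r{t_0})\nabla_{t,x}v\|_2+t_0^{-1}\|v\|_2\quad\text{at }t=t_0.
\]
\end{itemize}
Then for $t>0$,
\[
\|(t-r)\nabla_{t,x}v(t)\|_2+t\|\sn v(t)\|_2+t\|r^{-1}v(t)\|_2\lesssim\mathcal N,\qquad
\|v\|_{S([t,\infty))}\lesssim(\mathcal N/t)^c\|\vec v\|_\H^{1-c}.
\]
\end{lemma}

\begin{proof}
The $L^2\times\dot H_a^{-1}$ norm of $\vec v$ is conserved and is initially $O(\mathcal N)$. In case (b) we see this by writing $v_t=(v_t+v_r)-v_r$.

The function $r^{\frac{d-2}2-\nu}v$ solves a wave equation whose radial part is that of dimension $2+2\nu$. The usual conformal multiplier in that dimension shows that
\[
\|tv_t+rA_-v+(1+2\nu)v\|_2^2+\|rv_t+tA_-v\|_2^2+\|\sqrt{t^2+r^2}\,\sn v\|_2^2
\]
is conserved. It is initially $O(\mathcal N^2)$. This bounds $(t-r)v_t$, $(t-r)A_-v$ and $(t+r)\sn v$ in $L^2$. Hardy's inequality $\|r^{-1}w\|_2\le\nu^{-1}\|A_-w\|_2$, applied to $v$ cut off to $r\le t/2$, completes the first estimate.

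Finally, we apply the inequality $\|w\|_{p+1}\lesssim\prod_i\|\partial_iw\|_2^{1/d}$ in polar coordinate patches on dyadic shells and sum. This gives
\[
\|v\|_{p+1}\lesssim\|\nabla v\|_2^{1/d}\bigl(\|\sn v\|_2+\|r^{-1}v\|_2\bigr)^{1-1/d},
\]
and the second estimate follows from \eqref{interp}.
\end{proof}

Let $K_j=\{2^j\le t+r<2^{j+1}\}$. For functions on $\{t\geq1\}$, set
\[
\|z\|_Z^2=\sum_j\|z\|_{S(K_j)}^2,\qquad\|h\|_N^2=\sum_j\|h\|_{L^1_tL^2_x(K_j)}^2\le\|h\|^2_{L^1_tL^2_x}.
\]

\begin{lemma}\label{L:block}
If $\Box_az=h$ for $t\geq1$ and $\vec z(1)=\zeta$, then $\|z\|_Z\lesssim\|\zeta\|_\H+\|h\|_N$. Moreover, for $\theta<1$,
\[
\int_1^\infty\!\!\int_{r\le\theta t}\bigl(|\nabla_{t,x}z|^2+r^{-2}z^2\bigr)\,dx\,\frac{dt}t\lesssim_\theta\|\zeta\|_\H^2+\|h\|_N^2 .
\]
\end{lemma}

\begin{proof}
Split $h$ according to the sets $K_j$, and split $\zeta$ smoothly into pieces supported in $r\le2$ and in dyadic shells. The norms of the pieces of $\zeta$ are square summable by Hardy's inequality.

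The wave generated by the $j$th piece vanishes on $K_k$ for $k<j-3$. For $k>j+3$, we have $t\gtrsim2^k$ on its support in $K_k$. By Duhamel's formula and Lemma~\ref{L:conf}(a), its contribution to either norm on $K_k$ is then at most $C2^{-c(k-j)}$ times the norm of the piece. For $|k-j|\le3$ we use the Strichartz and energy estimates. Young's inequality concludes the proof.
\end{proof}

The next lemma is an exterior energy estimate in the spirit of \cite{DKM3}. We need it only for radial waves with $\nu<1$.

\begin{lemma}\label{L:channel}
Let $0<\nu<1$, $R>0$ and $t_-<0<t_+$. If $v$ is a radial finite-energy solution of $\Box_av=h$ in $\{r>R+|t|,\ t_-\le t\le t_+\}$, then
\[
\|(v_t,A_+v)(0)\|_{L^2(r>R)}\lesssim\sum_\pm\|(v_t,A_+v)(t_\pm)\|_{L^2(r>R+|t_\pm|)}+\|h\|_{L^1_tL^2_x}.
\]
\end{lemma}

\begin{proof}
By Duhamel's formula we may assume $h=0$. Put $\kappa=\frac12-\nu$ and $B_\pm=r^{\frac{d-1}2}(v_t\pm A_+v)$. Then
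\[
(\partial_t-\partial_r)B_+=-\tfrac\kappa rB_-,\qquad(\partial_t+\partial_r)B_-=\tfrac\kappa rB_+ .
\]
Since $|\kappa|<\frac12$, we can fix $\varphi_0\in(\frac\pi2|\kappa|,\frac\pi4)$. For $s=t/r\in[0,1)$, let
\[
\varphi=\varphi_0-|\kappa|\arcsin s,\qquad\alpha=-\tan\varphi,\qquad\beta=\cot\varphi .
\]
Then $\alpha',\beta'\geq0$ and $(1-s^2)\alpha'\beta'=\kappa^2(\beta-\alpha)^2$. Therefore
\[
(\partial_t-\partial_r)(\alpha B_+^2)+(\partial_t+\partial_r)(\beta B_-^2)=\frac{(1+s)\alpha'B_+^2+(1-s)\beta'B_-^2+2\kappa(\beta-\alpha)B_+B_-}r\geq0 .
\]
As $\alpha<0$, it follows that $\int_{R+t}^\infty(\alpha B_+^2+\beta B_-^2)\,dr$ is nondecreasing for $t\geq0$. Time reversal exchanges $B_+^2$ and $B_-^2$. We add the two resulting inequalities and use $\alpha(0)+\beta(0)>0$.
\end{proof}

For a cutoff $\chi=\chi(x/t)$, we define the \emph{cost} of removing a wave $v$ from the support of $\chi$ by
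\[
\mathcal C_\chi(v)=\int_1^\infty\!\!\int t\,\bigl|[\Box_a,\chi]v\bigr|^2\,dx\,dt .
\]
If $\chi$ is supported in $r\le\theta t$ with $\theta<1$, Lemma~\ref{L:block} gives $\mathcal C_\chi(v)\lesssim_\chi\|\vec v\|_\H^2$ for linear solutions. The cost can be made small when $v$ radiates little.

For small $\delta>0$, let $\chi_\delta(y)$ be a radial logarithmic cutoff with values in $[0,1]$. It equals $1$ for $|y|\le\delta^2$ and $0$ for $|y|\geq\delta$, and it satisfies $|y||\nabla\chi_\delta|+|y|^2|\nabla^2\chi_\delta|\lesssim|\log\delta|^{-1}$.

\begin{lemma}\label{L:cost}
Let $\Box_av=0$ and $\vec v(1)=\zeta$. For $t_-<1<t_+$, put
\[
\mathrm{rad}=\sum_\pm\|\vec v(t_\pm)\|_{\H(r>1+|t_\pm-1|)}.
\]
Then
\[
\mathcal C_{\chi_\delta}(v)\le\frac C{|\log\delta|}\|\zeta\|_\H^2+C_\delta\bigl(\mathrm{rad}^2+\|\zeta\|^2_{\H(r<8)}\bigr).
\]
\end{lemma}

\begin{proof}
By finite speed of propagation, the times $t\le4$ contribute at most $C_\delta\|\zeta\|^2_{\H(r<8)}$. Put $t'=t-2$. By the Hankel transform, the coefficient of a real spherical harmonic of degree $k$ in $v$ has the form
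\begin{equation}\label{hankel}
r^{-\frac{d-2}2}\operatorname{Re}\int_0^\infty e^{it'\xi}J_{\nu_k}(r\xi)\,b(\xi)\,\xi^{-\frac12}\,d\xi ,
\end{equation}
and $\|b\|_2^2$ is comparable to its energy, uniformly in $k$.

By the large-argument asymptotics of $J_{\nu_k}$, the corresponding coefficient of $r^{\frac{d-1}2}v_t$ is asymptotic in $L^2(dr)$ to $G(t'+r)$ as $t\to-\infty$. Here $b$ is a constant multiple of $\hat G|_{\xi>0}$, and the modulus of the constant does not depend on $k$. By finite speed of propagation, the functions $G1_{s>0}$ have total $L^2$ norm $O(\mathrm{rad})$.

Let $v^\flat$ be obtained from $v$ by replacing each $G$ with $G1_{s<0}$, and by discarding the radial part if $\nu<1$. By Lemma~\ref{L:channel}, $v-v^\flat$ has norm $O(\mathrm{rad}+\|\zeta\|_{\H(r<8)})$, so its cost is acceptable.

For $v^\flat$, each $b$ extends analytically to the upper half-plane. The $L^2$ bound for the Laplace transform gives $\|b(i\eta)\|_{L^2(d\eta)}\lesssim\|G\|_2$. For $r<t'$ we rotate the contour in \eqref{hankel} to the imaginary axis, first for $G\in C_c^\infty(-\infty,0)$ and then by density. We use the bounds
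\[
|J_\mu(z)|\le\frac{|z/2|^\mu e^{|\operatorname{Im}z|}}{\Gamma(\mu+1)},\qquad zI_\mu'(z)\le(\mu+z)I_\mu(z)\quad(z>0).
\]
At $r=\theta t'$, the coefficient $w$ of our harmonic in $v^\flat$ then satisfies
\[
r^{\frac{d-2}2}(|w|+r|w_t|+r|w_r|)\lesssim\int_0^\infty\mathcal K(t'\eta)\,\eta^{\frac12}|b(i\eta)|\,\frac{d\eta}\eta,
\]
where
\[
\mathcal K(z)=(\nu_k+\theta z)\frac{(\theta z/2)^{\nu_k}}{\Gamma(\nu_k+1)}e^{-(1-\theta)z}.
\]
Since $\nu_k\geq1$, for $\theta\le\frac12$ we have
\[
\|\mathcal K\|_{L^1(dz/z)}\lesssim\bigl(\tfrac\theta{2(1-\theta)}\bigr)^{\nu_k}\le\theta .
\]
By Young's inequality, the left-hand side above has $L^2(dt'/t')$ norm $O(\theta\|G\|_2)$. Also
\[
|[\Box_a,\chi_\delta]v|\lesssim|\log\delta|^{-1}r^{-2}(|v|+r|v_t|+r|v_r|).
\]
Summing over the harmonics, we find that the cost of $v^\flat$ for $t\geq4$ is at most
\[
C|\log\delta|^{-2}\int_{\delta^2}^{2\delta}\theta^{-2}\,\theta^2\,\frac{d\theta}\theta\,\|\zeta\|_\H^2\lesssim|\log\delta|^{-1}\|\zeta\|_\H^2.\qedhere
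\]
\end{proof}

\subsection{Concentration}

\begin{lemma}\label{L:conc}
Let $u_n$ solve \eqref{forced} in an open set, with $g_n\to0$ in $L^2_\loc$ and with \eqref{morrey} holding uniformly. Suppose that $w_n=u_n-Q\rightharpoonup0$ in $H^1_\loc$, where $Q\in\Q_a\cup\{0\}$. Suppose also that
\[
(\partial_t+b\cdot\nabla)w_n\to0\quad\text{in }L^2_\loc ,
\]
where $b$ is continuous, $|b|<1$, and $b=0$ on the axis. Let $\sigma$ be the weak limit of the measures $|w_n|^{p+1}dx\,dt$. Then:
\begin{itemize}
\item[(i)] $|\nabla w_n|^2+Vw_n^2-|\partial_tw_n|^2\rightharpoonup\sigma$;
\item[(ii)] $w_n\to0$ in $H^1_\loc$ off the support of $\sigma$;
\item[(iii)] at each point $P$ of that support, $\liminf_{s\to0}s^{-1}\sigma(\mathcal B(P,s))\geq c$, where $c>0$ depends only on $a$ and on a lower bound for $1-|b(P)|$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), test the difference of the equations for $u_n$ and $Q$ against $\phi w_n$. Then use Rellich's theorem and the Brezis--Lieb lemma.

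Next, we have $|\partial_tw_n|\le|b||\nabla w_n|+o_{L^2}(1)$. Away from the axis the potential term in (i) is negligible. Near the axis $b$ is small and we can use Hardy's inequality. Thus
\[
\limsup_{n\to\infty}\iint\phi^2m(w_n)\lesssim\int\phi^2\,d\sigma
\]
for $\phi$ supported near a given point, which gives (ii).

If (iii) fails for a small $c$, then Lemma~\ref{L:small} applies to $u_n$ on a small ball at a suitably chosen time. Hence $u_n$ is bounded in $L^q$ near $P$. Since $q>p+1$, $\sigma$ vanishes near $P$, a contradiction.
\end{proof}

\section{A Morawetz estimate without loss}\label{S:mor}

Let $\rho=\sqrt{t^2-r^2}$ in the cone $r<t$. Since $x\cdot\nabla V=-2V$, a solution of $\Box_au=f(u)+h$ satisfies
\[
h\,Du=\partial_t(u_tDu)-\nabla\cdot(\nabla u\,Du)-(t\partial_t+x\cdot\nabla+d)\mathsf L(u).
\]
We multiply by $\rho^{-1}$. The space-time vector fields $\rho^{-1}(t,x)$ and $\rho^{-3}(t,x)$ have divergence $d\rho^{-1}$ and $(d-2)\rho^{-3}$, respectively. Hence
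\begin{equation}\label{identity}
\partial_tP^0+\nabla\cdot P+\rho^{-3}(Du)^2=\rho^{-1}h\,Du,
\end{equation}
where
\begin{align*}
P^0&=\rho^{-1}\bigl(te(u)+u_t\Lambda u\bigr)-\tfrac{d-2}4t\rho^{-3}u^2,\\
P&=-\rho^{-1}\bigl(\nabla u\,Du+x\mathsf L(u)\bigr)-\tfrac{d-2}4x\rho^{-3}u^2 .
\end{align*}
If $u(t)$ has compact support in $r<t$, we put $\Theta[u](t)=\int P^0\,dx$.

The quantity $\Theta$ has a useful expression in the Poincar\'e ball. At time $t$, let
\begin{equation}\label{Phi}
y=\frac x{t+\rho},\qquad\Phi(y)=(t+\rho)^{\frac{d-2}2}u(t,x).
\end{equation}
At $t=1$ we have $dx=\rho(1+\rho)^d\,dy$ and $\rho\sim1-|y|$. Moreover,
\begin{equation}\label{ball}
\int\rho^{-1}\bigl(|\nabla u|^2-(\Lambda u)^2\bigr)-\tfrac{d-2}2\rho^{-3}u^2\,dx=\int_{|y|<1}|\nabla\Phi|^2\,dy .
\end{equation}
Indeed, the left-hand side is the quadratic form of $\rho^{-1}(-\Delta+(\Lambda+1)\Lambda)$. The principal parts of the two sides agree. The operator annihilates $(1+\rho)^{-\frac{d-2}2}$, because $(t+\rho)^{-\frac{d-2}2}$ solves the free wave equation. This proves \eqref{ball}.

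Completing the square in $P^0$ now gives
\[
\Theta[u](t)=\frac1{2t}\int\rho^{-1}(Du)^2\,dx+E[(\Phi,0)].
\]
H\"older's inequality gives
\begin{equation}\label{holder}
\int_{\Omega}\frac t\rho|u|^{p+1}\,dx\le\Bigl(\int_\Omega\frac t{\rho^3}u^2\,dx\Bigr)^{\frac13}\Bigl(t\int_\Omega|u|^q\,dx\Bigr)^{\frac23}.
\end{equation}
By Hardy's inequality at the boundary of the ball, $\int t\rho^{-3}u^2\,dx\lesssim\|\nabla\Phi\|_2^2$. It follows that for $0\le\theta<1$,
\begin{equation}\label{lower}
\Theta[u](t)\geq-Ct\|u(t)\|^q_{L^q(r\geq\theta t)}-C_\theta\|u(t)\|^{p+1}_{L^{p+1}(r<\theta t)} .
\end{equation}

We now modify a general solution so that it is supported inside the cone.

\begin{proposition}\label{P:mor}
There is $\eps_2>0$, depending only on $a$ and $d$, with the following property. Let $0<\theta_1<\theta_2<1$. Let $\chi=\chi(x/t)$ be smooth with values in $[0,1]$, equal to $1$ for $r\le\theta_1t$ and to $0$ for $r\geq\theta_2t$. Let $u$ solve \eqref{forced} on $[1,T]\times\R^d$, and let $\zeta\in\H$ agree with $\vec u(1)$ for $r\geq\theta_2$. Suppose that
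\[
\sup_j\|u\|_{S(K_j\cap\{r\geq\theta_1t\})}+\|\zeta\|_\H+\|g\|_{L^1_tL^2_x}\le\eps\le\eps_2 .
\]
Then there is $z$ with $\vec z(1)=\zeta$ and $\|z\|_Z\lesssim\|\zeta\|_\H+\|g\|_{L^1_tL^2_x}$ such that
\[
\tilde u=u-(1-\chi)z
\]
is supported in $r\le t-1+\theta_2$, and for $1\le t\le T$,
\begin{multline*}
\Theta[\tilde u](t)+\frac12\int_1^t\!\!\int\rho^{-3}(D\tilde u)^2\le\Theta[\tilde u](1)+2\,\mathcal C_\chi(v)\\
+C_\chi\Bigl(\eps^2\|\zeta\|_\H^2+\|g\|^2_{L^1_tL^2_x}+\iint tg^2\Bigr).
\end{multline*}
Here $v$ is the linear solution with $\vec v(1)=\zeta$.
\end{proposition}

\begin{proof}
We solve
\[
\Box_az=g+\mathsf N(z),\qquad\mathsf N(z)=\frac{f(u)-f(u-(1-\chi)z)}{1-\chi}\,1_{\{\chi<1\}},\qquad\vec z(1)=\zeta .
\]
We have $\mathsf N(0)=0$ and, with a constant independent of $\chi$,
\[
|\mathsf N(z)-\mathsf N(z')|\lesssim\bigl(|u|1_{\{r\geq\theta_1t\}}+|z|+|z'|\bigr)^{p-1}|z-z'| .
\]
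We apply H\"older's inequality on each $K_j$ and use Lemma~\ref{L:block}. This gives a contraction on a ball in $Z$. The fixed point obeys the stated bound, and $\|\mathsf N(z)\|_N\lesssim\eps^{p-1}\|z\|_Z$.

By the choice of $\mathsf N$,
\[
\Box_a\tilde u=f(\tilde u)+h,\qquad h=\chi g+[\Box_a,\chi]z .
\]
The data of $\tilde u$ are supported in $r\le\theta_2$, and $h$ is supported in $r\le\theta_2t$. The support property follows from finite speed of propagation.

We may therefore integrate \eqref{identity} for $\tilde u$ with no boundary term on the cone. We then use
\[
\rho^{-1}h\,D\tilde u\le\tfrac12\rho^{-3}(D\tilde u)^2+\tfrac12th^2 .
\]
Finally, we write $z=v+(z-v)$ in $h$ and bound $\mathcal C_\chi(z-v)$ by Lemma~\ref{L:block}.
\end{proof}

\section{Preclusion of elastic collisions}\label{S:rigid}

\begin{proposition}\label{P:rigid}
There are $\delta_0,\eps_0>0$, depending only on $a$ and $d$, with the following property. Let $T_n\to\infty$, and let $u_n$ solve \eqref{forced} on $[-T_n,T_n]\times\R^d$. Assume that:
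\begin{itemize}
\item[(H1)] $T_n\|g_n\|^2_{L^2_{t,x}}\to0$;
\item[(H2)] \eqref{morrey} holds uniformly in $n$;
\item[(H3)] $\sup_t\|\vec u_n(t)\|_{\H(r\geq\eta T_n)}\to0$ for every $\eta>0$;
\item[(H4)] $\|\vec u_n(t)\|_{\H(r\geq\delta_0\max(1,|t|))}\le\eps_0$ for all $t$.
\end{itemize}
Then, along a subsequence,
\begin{equation}\label{rigid}
\int_{-L}^L\|\partial_tu_n\|_2^2\,dt\to0\quad\text{for every }L,\qquad\lim_{R\to\infty}\limsup_{n\to\infty}\|\vec u_n(0)\|_{\H(r>R)}=0 .
\end{equation}
\end{proposition}

The proof occupies this section. We will fix $\delta$ in Lemma~\ref{L:first} and take $\delta_0=\delta^2/100$.

By (H2) we can translate time by at most $1$ so that $\int m(u_n(0))\,dx$ is bounded. This only replaces $\delta_0$ by $2\delta_0$ in (H4), and by Lemma~\ref{L:small} it does not affect \eqref{rigid}. Passing to a subsequence, we have $u_n\rightharpoonup U$ in $H^1_\loc$. By the equation, $\vec u_n(t)\to\vec U(t)$ in distributions for every $t$. All terms involving $g_n$ below tend to zero by (H1) and (H2).

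Let $Q$ be either $0$ or a rescaling of $\pm W_a$, and put $w_n=u_n-Q$. In this section $L$, $R$ and $T$ denote dyadic numbers that are at least $1$, and $\varpi_L=\min(1,r^2/L^2)$. Passing to a further subsequence, we define
\begin{align*}
\E(L)&=\lim_n\int\varpi_Lm(w_n(0))\,dx,\\
\J(L)&=\lim_n\frac1L\int_{-L}^L\!\int|\partial_tw_n|^2+\varpi_Lm(w_n)\,dx\,dt,\\
\A(L)&=\lim_n\frac1L\int_{-8L}^{8L}\!\int_{L<r<2L}m(w_n)\,dx\,dt,\\
\D(L)&=\lim_n\frac1{L^3}\int_{-L}^L\!\int_{r<\delta^2L}\bigl|(t+L\operatorname{sgn}t)\partial_tw_n+\Lambda w_n\bigr|^2\,dx\,dt .
\end{align*}
These quantities are bounded, and $\A(L)\lesssim\J(8L)$. Our goal is to prove that $\J(L)=o(1/L)$ for a suitable $Q$.

\subsection{Coercivity}
Fix a dyadic number $K\geq4\delta^{-2}$.

\begin{lemma}\label{L:coer}
For large $L$, we have $\J(L)\lesssim\mathcal W:=\E(L)+\D(KL)+\D(2KL)$.
\end{lemma}

\begin{proof}
We drop the index $n$ and all terms that vanish as $n\to\infty$. By Lemma~\ref{L:small}, $\int_{r>3L}m(w(t))\,dx\lesssim\E(L)$ for $|t|\le2L$. The two terms $\D$ control $w_t$ and $\Lambda w$ separately on $\{|t|<2L,\ r<4L\}$. Since $\langle\Lambda\psi,\psi\rangle=-\|\psi\|_2^2$ for compactly supported $\psi$, they control $w$ as well. Thus
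\begin{equation}\label{radialcontrol}
\int_{-2L}^{2L}\!\int_{r<4L}L^{-1}w_t^2+L^{-3}(w^2+r^2w_r^2)\,dx\,dt\lesssim\mathcal W .
\end{equation}

It remains to control the angular derivatives and $|w|^{p+1}$. We have $\Box_aw=\partial_wH(x,w)+g$, where $H=F(Q+w)-F(Q)-f(Q)w$. Since $|Q|+r|\nabla Q|\lesssim r^{-\frac{d-2}2}$, for every $\eta>0$ we have
\[
|H-F(w)|+\bigl|w\partial_wH-|w|^{p+1}\bigr|+|x\cdot\nabla_xH|\le\eta|w|^{p+1}+C_\eta r^{-2}w^2 .
\]
Let $\phi=L^{-3}r^2\phi_1(t/L)\phi_2(r/L)$. Here $\phi_1,\phi_2$ are nonnegative cutoffs, equal to $1$ on $[-1,1]$ and $[0,3]$, and supported in $[-2,2]$ and $[0,4]$, respectively. Put
\[
\mathsf X=\iint\phi|\nabla w|^2,\qquad\mathsf Y=\iint\phi|w|^{p+1}.
\]
By \eqref{radialcontrol} and the exterior bound, the multipliers $\phi w$ and $\phi\,x\cdot\nabla w$ give
\[
|\mathsf X-\mathsf Y|+\bigl|\tfrac d2\mathsf X-\tfrac{d+2}{p+1}\mathsf Y\bigr|\le C\eta\mathsf Y+C_\eta\mathcal W .
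\]
Since $\frac d2-\frac{d+2}{p+1}=\frac2d\neq0$, taking $\eta$ small yields $\mathsf X+\mathsf Y\lesssim\mathcal W$.
\end{proof}

\subsection{A first decay estimate}

\begin{lemma}\label{L:first}
If $\delta$ and then $\eps_0$ are chosen small enough, there is $\gamma_0>0$ such that $\E(L)+\J(L)\lesssim L^{-\gamma_0}$ for large $L$.
\end{lemma}

\begin{proof}
The corresponding quantities for $Q$ itself decay like a power of $L$, so we may take $Q=0$. Fix $L$, drop the index $n$, and put
\[
\mathsf I=L^{-2}\int_{r<8L}r^2m(u(0))\,dx,\qquad\mathsf O=\int_{r>L}m(u(0))\,dx .
\]
Let $\varphi$ be a radial cutoff equal to $1$ on $|y|\le\frac14$ and supported in $|y|\le\frac12$. Put $\zeta=(1-\varphi(x/L))\vec u(0)$. Then $\|\zeta\|_\H^2\lesssim\mathsf I+\mathsf O$ and $\|\zeta\|_\H\lesssim\eps_0$.

We apply Proposition~\ref{P:mor} with $\chi=\chi_\delta$, $\theta_1=\delta^2$ and $\theta_2=\frac12$, in the time variable $\tau=t+L$ and after rescaling by $L$. To check its hypothesis, we use (H4) and apply Lemma~\ref{L:small} on $O_\delta(1)$ time intervals for each $K_j$. This shows that the hypothesis holds with $\eps=C_\delta\eps_0$. We do the same for $u(-t)$. Let $\tilde u_\pm$ denote the two modified solutions.

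\emph{The cost.} Let $v$ be the linear solution with data $\zeta$. By Lemma~\ref{L:small}, $v$ differs from $u$ in $\{r>L+|t|\}$ by $O(\|\zeta\|_\H^p)+o(1)$. By (H3), Lemma~\ref{L:cost} therefore applies at the times $\pm T_n$ with $\mathrm{rad}\lesssim\|\zeta\|_\H^p+o(1)$. Thus the error terms in Proposition~\ref{P:mor} total at most
\[
\bigl(C|\log\delta|^{-1}+C_\delta\eps_0^2\bigr)\|\zeta\|_\H^2+C_\delta\mathsf I+o(1).
\]

\emph{The final time.} Write $\tilde u_+=u_1+u_2$ with $u_1=\varphi(x/(\delta^2\tau))u$. By (H3) and Lemma~\ref{L:small}, the $L^q_{t,x}$ norm of $u_2$ over $T_n/2\le t\le T_n$ is $O(\|\zeta\|_\H)+o(1)$. Choose a time in this interval at which
\[
\int m(u)\,dx\lesssim1,\qquad\tau\|u_2\|_q^q\lesssim\|\zeta\|_\H^q+o(1).
\]
By (H3), $\Theta[\tilde u_+]=\Theta[u_1]+\Theta[u_2]+o(1)$ at this time.

On the support of $u_1$ we have $|P^0-e|\lesssim(r/\tau)m$, and the energy there is concentrated in $r=o(\tau)$. Hence $\Theta[u_1]=E+o(1)$, where $E=E[\vec u(0)]$. Applying \eqref{lower} with $\theta=0$ to $u_2$, we get
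\[
\Theta[\tilde u_+]\geq E-C\|\zeta\|_\H^q-o(1).
\]
The same bound holds for $\tilde u_-$.

\emph{The initial time.} The data of $\tilde u_\pm$ are $\varphi(x/L)(u(0),\pm u_t(0))$. The terms $u_t\Lambda u$ cancel in the sum, so
\[
\Theta[\tilde u_+]+\Theta[\tilde u_-]\le2E[\varphi(x/L)\vec u(0)]+C\mathsf I\le2E-c\,\mathsf O+C\mathsf I .
\]
In the last step we used $\int_{r>L}e(u(0))\,dx\gtrsim\mathsf O$. This follows from the smallness of $\eps_0$ and Hardy's inequality, which holds with the sharp constant outside a ball.

We now add the two Morawetz inequalities. We choose $\delta$, and then $\eps_0$, so that the multiples of $\mathsf O$ in the errors are absorbed. Since $\tilde u_\pm=u(\pm t)$ for $r\le\delta^2\tau$, we obtain
\[
\D(L)+\E(8L)\lesssim\limsup_n\mathsf I\lesssim\E(8L)-\E(16L).
\]
Thus $\E(16L)\le(1-c)\E(8L)$, and so $\E$ and $\D$ decay like a power of $L$. Lemma~\ref{L:coer} gives the same for $\J$.
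\end{proof}

Lemma~\ref{L:first} proves the second assertion in \eqref{rigid}. We also record a consequence. On a dyadic shell of large radius, Lemma~\ref{L:small} bounds the energy of $w_n(0)$ by space-time averages over the neighboring shells. Hence
\begin{equation}\label{EA}
\E(L)\lesssim L^{-2}+\sum_R\min(1,R^2/L^2)\A(R).
\end{equation}

\subsection{Improved decay}
Put $\bar w=\bar U-Q$ and
\[
X_t(T)=T^{-2}\int_{r<T}|Q|\bigl(r|\nabla_{t,x}\bar w(t)|+|\bar w(t)|\bigr)\,dx .
\]

\begin{lemma}\label{L:second}
Let $\gamma_1=2$ if $Q=0$, and let $\gamma_1<\min(2,(p+1)\nu)$ otherwise. For large $L$,
\begin{equation}\label{second}
\J(L)\lesssim L^{-\gamma_1}+\sum_R\min(1,R^2/L^2)\A(R)+X_0(2KL)+\sum_{T\geq L}\frac1T\int_{-T}^TX_t(T)\,dt .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that the last sum is finite. We use \eqref{identity} in the time variable $\tau=t+L$. With $\varphi$ as above, set
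\[
Y[u]=\int\varphi(x/\tau)(P^0-e)\,dx .
\]
By \eqref{energy} and \eqref{identity}, up to terms involving $g$,
\[
\frac d{dt}Y[u]=-\int\varphi(x/\tau)\rho^{-3}(Du)^2\,dx+\frac1\tau\int_{\tau/4<r<\tau/2}\mathcal R(u)\,dx .
\]
Here $\mathcal R(u)$ is a rotation-invariant quadratic form in $(\nabla_{t,x}u,u/\tau)$ with bounded coefficients, plus a term $O(|u|^{p+1})$.

We integrate this identity from $t=0$ for $u_n$ and for $Q$, subtract, and add the corresponding identities for the reversed time direction. We let $n\to\infty$, and then let the upper limit tend to infinity after averaging it over a dyadic interval. Since $|Y[u]|\lesssim\int u_t^2+\varpi_\tau m(u)$, the upper limit contributes nothing, by Lemma~\ref{L:first}.

At $t=0$ the terms $u_t\Lambda u$ cancel again. The remaining integrand is $r^2/L^2$ times an expression of the same type as $\mathcal R$, with $u/r$ in place of $u/\tau$.

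Now substitute $u_n=Q+w_n$ and sort the terms.
\begin{itemize}
\item The terms quadratic in $Q$ cancel.
\item The terms quadratic in $w_n$ give a dissipation that controls $\D(L)$, and errors of size $\E(L)+\sum_{R\geq L/4}\A(R)$.
\item The terms of degree $p+1$ give the same errors, plus $O(L^{-\gamma_1})$. Here we use $\int_{r>R}|Q|^{p+1}\lesssim R^{-(p+1)\nu}$.
\item The terms bilinear in $Q$ and $w_n$ involve only $\bar w_n$, by rotation invariance, and we pass to the weak limit in them. In the one term $\iint\varphi\rho^{-3}\Lambda Q\,\tau\bar w_t$ we integrate by parts in time. Since $r|\nabla Q|\lesssim|Q|$, all of these terms are bounded by $X_0(L)+\sum_{T\geq L}\frac1T\int_{-T}^TX_t(T)\,dt$.
\end{itemize}
We apply the resulting bound for $\D$ at $KL$ and $2KL$, and conclude by Lemma~\ref{L:coer} and \eqref{EA}.
\end{proof}

\begin{lemma}\label{L:runA}
If $Q=0$, then $\J(L)\lesssim L^{-\gamma}$ for every $\gamma<\min(2,2\nu)$.
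\end{lemma}

\begin{proof}
Suppose that $L^\gamma\J(L)$ is unbounded, so that $\gamma>\gamma_0$. Choose $L_k$ to maximize
\[
\J(L)\min\{(L/k)^\gamma,(L/k)^{\gamma_0/2}\}.
\]
The maximum is attained, by Lemma~\ref{L:first}. Then $L_k^\gamma\J(L_k)\to\infty$, so $L_k\to\infty$, and
\begin{equation}\label{envelope}
\J(\theta L_k)\le\J(L_k)\max(\theta^{-\gamma},\theta^{-\gamma_0/2})\quad\text{for dyadic }\theta\geq L_k^{-1}.
\end{equation}
We claim that, along a subsequence,
\begin{equation}\label{claim}
\A(\theta L_k)=o(\J(L_k))\quad\text{for each dyadic }\theta>0 .
\end{equation}
Given the claim, \eqref{envelope} and dominated convergence show that the right-hand side of \eqref{second} at $L=L_k$ is $o(\J(L_k))$. This is a contradiction.

To prove \eqref{claim}, choose $n_k\to\infty$ sufficiently rapidly and put
\[
\psi_k(t,x)=\J(L_k)^{-\frac12}L_k^{\frac{d-2}2}w_{n_k}(L_kt,L_kx).
\]
By \eqref{envelope}, for each dyadic $\theta>0$,
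\begin{equation}\label{psibound}
\limsup_k\frac1\theta\int_{-\theta}^\theta\!\int|\partial_t\psi_k|^2+\varpi_\theta\bigl(|\nabla\psi_k|^2+r^{-2}\psi_k^2\bigr)\le\max(\theta^{-\gamma},\theta^{-\gamma_0/2}).
\end{equation}
On compact sets off the axis, the rescalings of $u_{n_k}$ and $Q$ tend to zero by Lemma~\ref{L:first}. Lemma~\ref{L:small} then shows that, on such sets, $\Box_a\psi_k\to0$ in $L^1_tL^2_x$ and the term $|w_{n_k}|^{p+1}$ in $\A$ is negligible. Let $\psi$ be a weak limit of $\psi_k$. It solves $\Box_a\psi=0$ off the axis and obeys \eqref{psibound}.

\emph{Step 1: $\psi=0$.} Project $\psi$ onto a spherical harmonic of order $\mu=\nu_j\geq1$ and mollify in time. At each time, the resulting function is in $L^2$ near the origin, and so is its image under $\L_a$, taken in $x\neq0$. The singular solution $r^{-\frac{d-2}2-\mu}$ is not in $L^2$ near the origin. By the limit point criterion \cite[Theorem~X.10]{RS}, the function therefore lies locally in the domain of $\L_a$.

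It is thus a finite-energy linear wave on all of $\R^{1+d}$. By the spectral theorem, the time average of its kinetic energy converges to half of its energy. By \eqref{psibound}, as $\theta\to\infty$, it vanishes.

If $\nu<1$, the radial part remains. We apply Lemma~\ref{L:channel} with $t_\pm\to\pm\infty$ chosen by means of \eqref{psibound}. This gives $\bar\psi_t=A_+\bar\psi=0$, so
\[
\bar\psi=c\,r^{-\frac{d-2}2-\nu}.
\]
For this function the left-hand side of \eqref{psibound} is a positive multiple of $c^2\theta^{-2\nu}$. Since $\gamma<2\nu$, letting $\theta\to0$ gives $c=0$.

\emph{Step 2: strong convergence.} Let $\mathsf M^{\alpha\beta}$ be the weak limits of the measures $\partial_\alpha\psi_k\partial_\beta\psi_k$ off the axis. Since $\psi_k\to0$ in $L^2_\loc$ there, the multiplier $\phi\psi_k$ gives $\mathsf M^{00}=\sum_i\mathsf M^{ii}$. The linear version of \eqref{momentum} then gives $\partial_t\mathsf M^{0i}=\sum_j\partial_j\mathsf M^{ij}$.

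Fix $r_0>0$. Take $h(r)$ with $h=0$ for $r\le r_0$, $h''>0$ for $r>r_0$, and $h'\le1$. Test the last identity against $\nabla h$ times a space-time cutoff at scale $\theta$. We obtain
\[
\sum_{i,j}\int_{|t|+r<\theta/2}\partial_i\partial_jh\,d\mathsf M^{ij}\lesssim\theta^{-1}\mathsf M^{00}(\{|t|<\theta\})\lesssim\theta^{-\gamma_0/2}.
\]
The Hessian of $h$ is positive definite for $r>r_0$. Letting $\theta\to\infty$ and then $r_0\to0$, we get $\mathsf M=0$. This proves \eqref{claim}.
\end{proof}

If $\nu>\frac12$, Lemma~\ref{L:runA} gives $\J(L)=o(1/L)$. Otherwise we have to subtract the tail.

\begin{lemma}\label{L:runB}
If $\nu\le\frac12$, there are $Q$ and $\gamma>1$ such that $\J(L)\lesssim L^{-\gamma}$.
\end{lemma}

\begin{proof}
By \eqref{range} we can fix $\nu'<\nu$ and $\gamma,\gamma_1$ with
\[
1<\gamma<\gamma_1<\min(2,\nu+p\nu').
\]
In particular $p\nu'>\nu$. Put $\mathsf O_n(t,R)=\int_{r>R}m(u_n(t))\,dx$.

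When $\mathsf O_n(t,R)$ is small, Lemma~\ref{L:small} bounds $f(u_n)$ in $L^1_tL^2_x$ on the exterior cone based on $\{t\}\times\{r>R\}$. We apply Lemma~\ref{L:channel} to $\bar u_n$ on that cone, up to the times $\pm T_n$, and use (H3). When $\mathsf O_n(t,R)$ is not small we use the trivial bound. In both cases,
\begin{equation}\label{super}
\|(\bar U_t,A_+\bar U)(t)\|_{L^2(r>R)}\lesssim\liminf_n\min\bigl(\mathsf O_n(t,R)^{\frac p2},\mathsf O_n(t,R)^{\frac12}\bigr).
\end{equation}

By Lemma~\ref{L:runA}, \eqref{EA} and Lemma~\ref{L:small}, the right-hand side of \eqref{super} is $O(R^{-p\nu'})$ for $|t|\le R/2$. For such $t$, the space and time derivatives of $r^{\frac{d-2}2+\nu}\bar U$ therefore have $L^1(dr)$ norm $O(R^{\nu-p\nu'})$ on $[R,2R]$. Hence this function has a limit as $r\to\infty$, and the limit does not depend on $t$.

Let $Q$ be the rescaling of $\pm W_a$ with the same limit, or $Q=0$ if the limit is zero. The formula for $W_a$ gives $\|A_+Q\|_{L^2(r>R)}\lesssim R^{-p\nu}$ and $\int_{r>R}m(Q)\lesssim R^{-2\nu}$. Put
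\[
\alpha_t(R)=\|(\bar w_t,A_+\bar w)(t)\|_{L^2(r>R)}.
\]
Since $p\geq2$, \eqref{super} yields
\begin{equation}\label{alpha}
\alpha_t(R)\lesssim R^{-p\nu}+\liminf_n\int_{r>R}m(w_n(t))\,dx,\qquad\alpha_t(R)\lesssim R^{-p\nu'}\ \text{ if }|t|\le\tfrac R2 .
\end{equation}
Integrating $A_+\bar w$ inward from infinity, we get
\begin{equation}\label{inward}
\bigl\||\nabla_{t,x}\bar w|+|\bar w|/r\bigr\|_{L^2(R<r<2R)}\lesssim\sum_{R'\geq R}(R'/R)^\nu\alpha_t(R').
\end{equation}

We now estimate $X_t(T)$ for $|t|\le T$. Put $\mathsf m(t)=1+\liminf_n\int m(w_n(t))\,dx$. By (H2) and (H4), its average over $[-T,T]$ is bounded, and so is $\mathsf m(0)$. Since $\|Q/r\|_{L^2(R<r<2R)}\lesssim R^{-\nu}$, \eqref{inward} gives
\[
X_t(T)\lesssim T^{-2}\mathsf m(t)+T^{-2}\sum_{R}\min(R,T)^{2-2\nu}R^\nu\alpha_t(R).
\]
Fix a large $R_0$. For $R\le R_0$ we use $\alpha_t(R)\lesssim\mathsf m(t)$. For $R_0<R\le2T$ we use the first bound in \eqref{alpha}, and for $R>2T$ the second. We obtain
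\[
X_t(T)\lesssim R_0^{-\nu}\liminf_n\int\varpi_Tm(w_n(t))\,dx+R_0^2T^{-2}\mathsf m(t)+T^{-\gamma_1}.
\]
By Fatou's lemma and \eqref{EA}, the inequality \eqref{second} becomes
\[
\J(L)\lesssim R_0^2L^{-\gamma_1}+\sum_R\min(1,R^2/L^2)\A(R)+R_0^{-\nu}\sum_{T\geq L}\J(T),
\]
with a constant independent of $R_0$.

We now repeat the proof of Lemma~\ref{L:runA} with the present $Q$ and $\gamma$. By \eqref{envelope}, the last sum at $L=L_k$ is $O(\J(L_k))$, so it is absorbed when $R_0$ is large. The hypothesis $\gamma<2\nu$ was used only to show that $\bar\psi=0$. This now follows from \eqref{inward} and the second bound in \eqref{alpha}, because $L_k^{-2p\nu'}=o(\J(L_k))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:rigid}]
In all cases $\partial_tw_n=\partial_tu_n$ and $L\J(L)\to0$. The quantity $\limsup_n\int_{-L}^L\|\partial_tu_n\|_2^2\,dt$ is nondecreasing in $L$ and is at most $L\J(L)$. It therefore vanishes.
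\end{proof}

\section{Resolution of a cluster}\label{S:cluster}

Let $\Sigma$ be a spacelike hyperplane through the origin, with $\Sigma=\{t=0\}$ if $a\neq0$. We measure norms on $\Sigma$ in the Lorentz frame in which it is horizontal.

\begin{proposition}\label{P:cluster}
Let $u_n$ solve \eqref{forced} in a neighborhood $\mathcal O$ of the origin of $\R^{1+d}$, with $g_n\to0$ in $L^2(\mathcal O)$ and with \eqref{morrey} holding uniformly. Suppose that $u_n\to0$ in $H^1_\loc$ off the axis. Then, along a subsequence and on a neighborhood of the origin in $\Sigma$,
\[
u_n=\sum_{j=1}^J\lambda_{j,n}^{-\frac{d-2}2}Q_j\bigl(\tfrac{x-x_{j,n}}{\lambda_{j,n}}\bigr)+o(1)
\]
in the energy norm, including the time derivative. Here $\lambda_{j,n}\to0$, $x_{j,n}\to0$, and the parameters are orthogonal as in Definition~\ref{D:multi}. If $a=0$, then $Q_j\in\Q_0$. If $a\neq0$, each soliton is pinned, or is free with velocity zero.
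\end{proposition}

\begin{proof}
We first localize. Cut off $\vec u_n(0)$ at a small fixed radius, and glue $u_n$ to the small exterior solution given by Lemma~\ref{L:small}. We may then assume that $u_n$ is defined on a fixed slab $[-T,T]\times\R^d$ and that
\[
\sup_t\|\vec u_n(t)\|_{\H(r\geq\eta)}\to0\quad\text{for every }\eta>0.
\]
The energies $E[\vec u_n(t)]$ converge along a subsequence, uniformly in $t$, to a finite number $E_*$. We call it the mass of the cluster.

Let $\mathfrak m>0$ be a small constant, depending only on $a$ and $d$. We induct on the least integer $k\geq1$ with $E_*<k\mathfrak m$. For each $k$ we treat $a=0$ first.

\emph{Choice of center.} This step is needed only when $a=0$. Suppose that
\[
\liminf_n\|u_n\|_{\H(\Sigma\cap\mathcal B(0,s))}\geq\eps_1\quad\text{for every }s>0.
\]
We then translate along $\Sigma$ so that the origin is the center of a smallest ball in $\Sigma$ on which the norm of $u_n$ equals $\eps_1/2$. These translations tend to zero. Otherwise we pass to a subsequence on which the norm is less than $\eps_1$ on some fixed ball, and we do not translate.

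\emph{Choice of scale.} Let $\lambda_n$ be the largest $\lambda\le T$ such that
\begin{equation}\label{saturate}
\sup_{|t|\le\lambda}\|\vec u_n(t)\|_{\H(r\geq\delta_0\lambda)}\geq\eps_0 .
\end{equation}
Then $\lambda_n\to0$. If no such $\lambda$ exists along a subsequence, we instead take $\lambda_n\to0$ so fast that the rescaled solutions tend to zero in $H^1_\loc$. In either case, after rescaling by $\lambda_n$, the hypotheses of Proposition~\ref{P:rigid} hold. We continue to write $u_n$ for the rescaled solutions.

\emph{The limit.} By \eqref{rigid}, $u_n$ converges weakly to a stationary solution $Q\in\Q_a\cup\{0\}$, and Lemma~\ref{L:conc} applies with $b=0$. By part (i) of that lemma and the Brezis--Lieb lemma,
\[
e(u_n)\rightharpoonup e(Q)+\tfrac1d\sigma .
\]
By \eqref{energy}, $\sigma$ does not depend on time. By part (iii) and \eqref{morrey}, it is therefore a finite sum of vertical lines:
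\[
\tfrac1d\sigma=\sum_i\mathfrak m_i\,dt\otimes\delta_{x_i},\qquad\mathfrak m_i\geq\mathfrak m .
\]
Off these lines, $u_n\to Q$ strongly. By the second assertion in \eqref{rigid} and Lemma~\ref{L:small}, no energy escapes to infinity, either on $\Sigma$ or on bounded time intervals. In particular,
\[
E_*=E[(Q,0)]+\sum_i\mathfrak m_i .
\]
By Sobolev's inequality, $E[(Q,0)]\geq\mathfrak m$ if $Q\neq0$. If there is no line, the proof is complete. This includes the case $k=1$.

\emph{Sub-clusters.} Let $P_i$ be the point where the $i$th line meets $\Sigma$. Rescale $u_n$ about $P_i$ by factors $s_n\to0$. If $s_n\to0$ slowly enough, the resulting sequence satisfies the hypotheses of the proposition and has mass $\mathfrak m_i$. When $x_i\neq0$, we include the potential in $g_n$ and take $a=0$. Moreover, $u_n-Q\to0$ on $\Sigma$ outside the balls $\mathcal B(P_i,cs_n)$, for any $c>0$.

It therefore suffices to know the proposition for each sub-cluster. Their decompositions, together with $Q$ if $Q\neq0$, then give that of $u_n$. The parameters are orthogonal, because different sub-clusters lie at distance $\sim1$ from each other and have scales $o(1)$.

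If $Q\neq0$, or if there are at least two lines, then $\mathfrak m_i\le E_*-\mathfrak m$ for every $i$ and the inductive hypothesis applies.

Suppose finally that $Q=0$ and that there is exactly one line. Then $\lambda_n$ was chosen by \eqref{saturate}, and so the line is not the axis. If $a\neq0$, the sub-cluster is governed by the equation without potential, which has already been treated for this $k$.

If $a=0$, this case cannot occur. By Lemma~\ref{L:small}, there are balls of radius $o(1)$ about $P_1$ on which the norm of $u_n$ is at least $\frac34\eps_1$. The same lemma shows that the norm on each fixed ball about $P_1$ is eventually at least $\eps_1$, so we did translate when choosing the center. Hence there are balls of radius $o(1)$ about the origin on which the norm is $\eps_1/2$. This contradicts the strong convergence off the line.
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

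\subsection{Reduction to a cone}
Fix a small $\eps\ll\min(\eps_1,\eps_2)$. We reduce both parts of the theorem to the following setting.

\begin{quote}
The function $u$ solves \eqref{forced} on $I\times\R^d$ and is bounded in $\H$. Either $I=[1,\infty)$, $T_*=\infty$ and $g=0$, or $I=(0,t_0]$, $T_*=0$ and $g\in L^\infty_tL^2_x$. In $\{r\geq t\}$, $u$ agrees with a solution $u^*$ on $\overline I\times\R^d$, and
\[
\|\vec u^*\|_{L^\infty_t\H}+\|u^*\|_S+\|g\|_{L^1_tL^2_x}\le\eps .
\]
\end{quote}

If $T_+=\infty$, we apply Lemma~\ref{L:small} outside a large ball, translate in time, and rescale. The same lemma shows that $\|\vec u(t)\|_{\H(r\geq\theta t)}\to0$ for every $\theta>1$.

If $T_+<\infty$, we use the standard construction of the regular part from \cite{DKM1}. Let $\mathcal Z$ be the set of points $z$ such that
\[
\liminf_{t\to T_+}\|\vec u(t)\|_{\H(B(z,s))}\geq\eps_1\quad\text{for all }s>0.
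\]
This set is finite, since $u$ is bounded. By Lemma~\ref{L:small}, $\vec u(t)$ converges strongly outside every neighborhood of $\mathcal Z$ to some $\vec u_*\in\H$.

Fix $z\in\mathcal Z$. Move $(T_+,z)$ to the origin and reverse time. If $z\neq0$, take $a=0$ and let $g$ be the potential term, restricted to a small ball about $z$. Let $u^*$ be the solution whose data at $t=0$ are a small extension of the restriction of $\vec u_*$ to that ball. For $t_0$ small, $u=u^*$ just outside the cone $r\le t$. We replace $u$ by $u^*$ in the whole exterior of the cone.

For a sequence $T_n\to T_*$, we write
\[
u_n(t,x)=T_n^{\frac{d-2}2}u(T_nt,T_nx).
\]
The rescaled forcing terms tend to zero in $L^2_\loc$, and $u_n\to0$ in $H^1_\loc(\{r>t>0\})$. After passing to a subsequence, $u_n\rightharpoonup U$. The limit is a weak solution, bounded in $\H$ and supported in $r\le t$.

\subsection{The light cone}

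\begin{lemma}\label{L:cone}
\leavevmode
\begin{itemize}
\item[(i)] Any weak limit of the measures $|\partial_tu_n+\partial_ru_n|^2+|\sn u_n|^2$ vanishes on the cone $\{r=t>0\}$.
\item[(ii)] There are $\theta_0\in(\frac12,1)$ and a neighborhood $I'\subset I$ of $T_*$ such that
\[
\|u\|_{S(K_j\cap\{r\geq\theta_0t,\ t\in I'\})}\lesssim\eps\quad\text{for all }j\in\mathbb Z.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathsf G$, $\slashed{\mathsf M}$ and $\sigma$ be the restrictions to the cone of the limits of $|\partial_tu_n+\partial_ru_n|^2$, $|\sn u_n|^2$ and $|u_n|^{p+1}$, respectively.

Test \eqref{energy} and \eqref{momentum} against $\eta\,\psi(\frac{t-r}\eta)\phi$, where $\psi\in C_c^\infty(\R)$ and $\psi'(0)=1$. Let $n\to\infty$ and then $\eta\to0$. It follows that the limits of
\[
e+u_tu_r\qquad\text{and}\qquad u_tu_r+u_r^2+\mathsf L
\]
vanish on the cone. Their sum is $(u_t+u_r)^2$, so $\mathsf G=0$. The first of them then gives $\frac12\slashed{\mathsf M}=\frac1{p+1}\sigma$.

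Next, test the equations for $u_n$ and $U$ against $\phi u_n$ and $\phi U$. This shows that the limit of $u_t^2-|\nabla u|^2+|u|^{p+1}$ is absolutely continuous near the cone. Since $\mathsf G=0$, we get $\slashed{\mathsf M}=\sigma$. Therefore $\slashed{\mathsf M}=\sigma=0$, which proves (i).

The region $r\geq t$ is controlled by $u^*$. If (ii) fails, there are thus $T_n\to T_*$ and $\eta_n\to0$ such that $u_n$ has $S$ norm larger than $C\eps$ on $\{2\le t\le8,\ r\geq t-\eta_n\}$. Here $C$ is a large constant.

Let $\zeta_n(t)$ be $\vec u_n(t)$ multiplied by a cutoff that equals $1$ for $|r-t|\le\eta$ and vanishes for $|r-t|\geq2\eta$. Since $U=0$ outside the cone, Poincar\'e's inequality gives
\[
\lim_n\int_1^2\!\!\int_{|r-t|\le2\eta}\eta^{-2}u_n^2\lesssim\int_1^2\!\!\int_{|r-t|\le2\eta}|\nabla U|^2\to0\quad\text{as }\eta\to0 .
\]
Together with (i), this has the following consequence. For $\eta$ small and $n$ large, there is $t_n\in[1,2]$ at which the quantity $\omega$ of Lemma~\ref{L:conf}(b) for $\zeta_n(t_n)$ is as small as we wish. At the same time, $\vec u_n(t_n)-\zeta_n(t_n)$ has norm $O(\eps)$ on $r\geq t_n-\eta$.

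By Lemmas~\ref{L:conf} and~\ref{L:small}, $u_n$ then has $S$ norm $O(\eps)$ on $\{t_n\le t\le8,\ r\geq t-\eta\}$. This is a contradiction.
\end{proof}

\subsection{The interior of the cone}

\begin{lemma}\label{L:finite}
For every $\theta<1$, we have $\displaystyle\int_I\int_{r<\theta t}t^{-3}(Du)^2\,dx\,dt<\infty$.
\end{lemma}

\begin{proof}
We may assume $\theta\geq\theta_0$. Let $[t_1,t_2]\subset I'$ with $t_2\geq2t_1$. We apply Proposition~\ref{P:mor} in the time variable $t+t_1$, rescaled by $2t_1$, with $\theta_1=\theta$ and $\zeta=\vec u^*(t_1)$. Its hypothesis follows from Lemma~\ref{L:cone}(ii).

The right-hand side of the Morawetz inequality is bounded uniformly in $t_1$ and $t_2$. By \eqref{lower} and Lemma~\ref{L:cone}(ii), $\Theta[\tilde u]$ is uniformly bounded below at some time in $[t_2/2,t_2]$. Hence
\[
\int_{t_1}^{t_2/2}\!\!\int_{r<\theta t}t^{-3}(Du+t_1u_t)^2\,dx\,dt\lesssim_\theta1 .
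\]
The contribution of $t_1u_t$ is bounded, and the lemma follows.
\end{proof}

\begin{lemma}\label{L:rays}
We have $U=0$. Along a subsequence, $u_n\to0$ in $H^1_\loc(\{t>0\})$ off the cone and off finitely many rays $x=ty_i$, where $|y_i|\le\theta_0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:finite}, $Du_n\to0$ in $L^2_\loc(\{r<t\})$. Thus $U$ is self-similar. We exclude this by unique continuation, as in \cite{KM,MMZ}.

The function $U(1)$ lies in $H^1_0$ of the unit ball, and it lies in $L^q$ near the boundary by Lemma~\ref{L:cone}(ii). By Hardy's inequality and \eqref{holder}, both $\rho^{-3}U(1)^2$ and $\rho^{-1}|U(1)|^{p+1}$ are integrable. Define $\Phi$ from $U$ by \eqref{Phi}. Then $\Phi/(1-|y|)\in L^2$ and $\Phi\in L^{p+1}$, and by \eqref{ball},
\[
\L_a\Phi=|\Phi|^{p-1}\Phi\quad\text{in }|y|<1 .
\]
Caccioppoli's inequality, with cutoffs approaching the boundary, gives $\Phi\in H^1_0$. By the Brezis--Kato theorem \cite{BK} and elliptic regularity, $\Phi$ is $C^2$ on $0<|y|\le1$.

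The Pohozaev field $\nabla\Phi\,\Lambda\Phi-y\,e(\Phi)$ is divergence free. Its flux through $|y|=s$ tends to zero along a sequence $s\to0$, because $m(\Phi)$ is integrable. Hence the normal derivative of $\Phi$ vanishes on $|y|=1$. The extension of $\Phi$ by zero is then a solution for $y\neq0$, and unique continuation \cite{Ar} gives $\Phi=0$.

We can now apply Lemma~\ref{L:conc} in $\{r<t\}$, with $Q=0$ and $b=x/t$. By part (i), $\mathsf L(u_n)\rightharpoonup-\sigma/d$. Note that
\[
P^0=\rho^{-1}(u_tDu-t\mathsf L)-\tfrac{d-2}4t\rho^{-3}u^2 .
\]
Passing to the limit in \eqref{identity}, we find that $\rho^{-1}\sigma\,(t,x)$ is divergence free. In the coordinates $(t,y)$ with $y=x/t$, this means that $\rho^{-1}\sigma=\frac{dt}t\otimes\mu(dy)$ for some measure $\mu$.

By part (iii), $\mu$ is a locally finite sum of atoms. By Lemma~\ref{L:cone}(ii), it is supported in $|y|\le\theta_0$. Part (ii) completes the proof.
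\end{proof}

We apply Proposition~\ref{P:cluster} at each point $(1,y_i)$. If $y_i\neq0$, we first include the potential in $g_n$ and perform a Lorentz transformation that makes the ray vertical. We take $\Sigma$ to be the image of $\{t=1\}$. Returning to the original frame, we conclude the following.

\begin{equation}\label{inside}
\parbox{0.85\textwidth}{Along a subsequence of any $T_n\to T_*$, and for every $\theta<1$, $\vec u(T_n)$ equals a multi-soliton sequence up to $o(1)$ in $\H(r<\theta T_n)$. Its parameters satisfy $\lambda_{j,n}/T_n\to0$ and $x_{j,n}/T_n\to\ell_j$.}
\end{equation}

When $a=0$, a soliton with $|x_{j,n}|/\lambda_{j,n}$ bounded is recentered at the origin so as to fit Definition~\ref{D:multi}.

\subsection{The radiation}
It remains to treat the region near the cone. As in \cite{DJKM}, we use the fact that outgoing data keep their energy near the cone.

Fix $\theta\in(\theta_0,1)$. Let $\varphi$ equal $1$ on $\theta\le|y|\le2$ and be supported in $\theta_0<|y|<3$. By Lemmas~\ref{L:cone}(i) and~\ref{L:rays}, we can choose one time $t_k$ in each dyadic interval, with $t_k\to T_*$, so that the data
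\[
\zeta_k=\varphi(x/t_k)\vec u(t_k)
\]
satisfy $\omega\to0$ in Lemma~\ref{L:conf}(b). Let $v_k$ be the linear solution with $\vec v_k(t_k)=\zeta_k$. By that lemma, for every $\eta>0$,
\begin{equation}\label{shell}
\|v_k\|_{S([t_k,\infty))}+\sup_{t\geq t_k}\|\vec v_k(t)\|_{\H(|r-t|\geq\eta t_k)}\to0 .
\end{equation}
Put $\Omega_k=\{t\geq t_k,\ r\geq t-(1-\theta)t_k\}$ and $\theta'=1-\frac{1-\theta}4$. For $t_k\le t\le4t_k$, the set $\Omega_k$ contains $\{r\geq\theta't\}$. These time intervals cover a neighborhood of $T_*$.

\emph{The global case.} On $r\geq\theta t_k$ we have $\vec u(t_k)=\zeta_k+o(1)$. By Lemma~\ref{L:small}, $u=v_k+o(1)$ in the energy norm on $\Omega_k$, uniformly in time.

Let $\langle\cdot,\cdot\rangle$ be the conserved inner product of the linear flow. Evaluating at the time $t_j$ and using \eqref{shell}, we find that $\langle v_j-v_k,v_k\rangle\to0$ as $k\to\infty$, uniformly in $j\geq k$. Thus
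\[
\|v_j-v_k\|^2=\|v_j\|^2-\|v_k\|^2+o(1).
\]
The bounded sequence $\|v_k\|$ therefore converges, and $v_k$ is a Cauchy sequence. Let $v$ be its limit. As $t\to\infty$, we have $\vec u(t)-\vec v(t)\to0$ on $r\geq\theta't$. By \eqref{shell}, $\vec v(t)\to0$ on $r\le\theta't$. Together with \eqref{inside}, this proves Theorem~\ref{T:main}(i).

\emph{The blowup case.} On $r\geq\theta t_k$ we now have $\vec u(t_k)=\vec u^*(t_k)+\zeta_k+o(1)$. By Lemma~\ref{L:small}, $u=u^*+v_k+o(1)$ on $\Omega_k$, up to the time $t_0$.

At $t=t_0$, the energy of $v_k$ is concentrated in the shell $|r-t_0|\le(1-\theta)t_k$. The energies of the fixed functions $\vec u(t_0)$ and $\vec u^*(t_0)$ in this shell tend to zero. Hence $\|\zeta_k\|_\H\to0$.

It follows that $\vec u(t)-\vec u^*(t)\to0$ on $r\geq\theta't$ as $t\to0$. Also $\vec u^*(t)\to\vec u^*(0)$, and $\vec u^*(0)$ has vanishing norm on $r\le t$. We combine this with \eqref{inside} at each point of $\mathcal Z$ and restore the direction of time. This proves Theorem~\ref{T:main}(ii).\qed

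\begin{proof}[Proof of Corollary~\ref{C:radial}]
Each soliton in Theorem~\ref{T:main} is a weak limit of translates and rescalings of $\vec u(t_n)$. For radial $u$, such a limit vanishes if $|x_{j,n}|/\lambda_{j,n}\to\infty$. Hence all the solitons are pinned and radial.

For a radial $Q\in\Q_a$, the function $\psi=r^{\frac{d-2}2}Q$ solves
\[
\psi''=\nu^2\psi-|\psi|^{p-1}\psi
\]
in the variable $\log r$, and it is homoclinic to $0$. Thus $Q$ is a rescaling of $\pm W_a$. Conservation of energy then shows that $J$ does not depend on the sequence of times, which gives the decomposition for all $t$ near $T_+$.

Finally, subtract the radiation from $u$ and multiply by $r^{\frac{d-2}2}$. The result depends continuously on $t$ in $L^\infty$, and it is uniformly close to a sum of $J$ separated bumps in $\log r$. The ordered list of signs is therefore constant for $t$ near $T_+$.
\end{proof}

\end{document}
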